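\documentclass[12pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conjecture}[thm]{Conjecture}
\newtheorem*{thmA}{Theorem \ref{main}}
\newtheorem*{thmB}{Theorem \ref{poly}}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\newcommand{\qb}[2]{\genfrac{[}{]}{0pt}{}{#1}{#2}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\Z}{\mathbb{Z}}

\title{The lower bound in the Turaev--Viro volume conjecture\\ for polyhedral $3$-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Every simple convex polyhedron determines a hyperbolic link complement, assembled from four copies of a right-angled ideal polyhedron. We prove that the Turaev--Viro invariants of all these manifolds grow at least at the rate conjectured by Chen and Yang. More generally, we prove the lower bound in the volume conjecture for every simple hyperideal polyhedron, with arbitrary dihedral angles, after a bounded change of the colors. No decomposition into octahedral or nearly octahedral pieces is needed. The proof rests on an exact identity that pairs the state sum with an integral which is exponentially small by convexity. The matching upper bound is not proved here.
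\end{abstract}

\section{Introduction}

Let $r$ be an odd integer and let $TV_r(M)$ be the Turaev--Viro invariant of a compact orientable $3$-manifold $M$ at the root $q=e^{2\pi i/r}$. We use the $SU(2)$-version. The $SO(3)$-version differs from it by a power of $2$ that does not depend on $r$ \cite{DKY}, so our results hold for both.

\begin{conjecture}[Chen--Yang \cite{CY}]\label{CYconj}
If $M$ is hyperbolic, then, as $r$ runs over the odd integers,
\[
\lim_{r\to\infty}\frac{2\pi}{r}\log|TV_r(M)|=\vol(M).
\]
\end{conjecture}

Detcherry and Kalfagianni \cite{DK} proposed an extension in which $\vol(M)$ is replaced by the normalized simplicial volume $v_3\|M\|$. Kumar and Melby \cite{KM} verified it for manifolds glued along tori from arbitrarily many hyperbolic pieces, and further gluing results appear in \cite{DKM,KMW}.

The pieces used in \cite{KM} are made of regular ideal octahedra. As for the fundamental shadow links \cite{BDKY}, the lower bound comes from showing that a sum of products of $6j$-symbols has no cancellation, so that it is at least as large as its octahedral term. Recent work reaches long Dehn fillings of fundamental shadow links \cite{Shen,MWYY} and manifolds with one-edge triangulations \cite{MWY}. For a general manifold the state sum has many variables, its terms are far larger than the expected answer, and a lower bound has to survive massive cancellation.

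This difficulty is already present for planar graphs. Let $\Gamma$ be the $1$-skeleton of a simple polyhedron, and write $\langle\Gamma,c\rangle^U$ for its unitary spin network with coloring $c$. The following conjecture goes back to Costantino, Gu\'eritaud and van der Veen \cite{CGV}, who used a different root of unity. For the root $q$, see \cite{KoMu,Be} and \cite[Conjecture 7.2]{BY}.

\begin{conjecture}\label{polyconj}
Let $P$ be a simple hyperideal polyhedron with $1$-skeleton $\Gamma$ and dihedral angles $\alpha_e$. If $c_r$ are admissible colorings with $|2\pi c_r(e)/r-\pi|\to\alpha_e$, then
\[
\lim_{r\to\infty}\frac{2\pi}{r}\log|\langle\Gamma,c_r\rangle^U|=\vol(P).
\]
\end{conjecture}

The closest earlier work is that of Belletti \cite{Be}. He conjectured that the largest growth rate over all colorings is the volume of the realization $P_\Gamma$ whose dihedral angles are all zero. He related this to Conjecture \ref{CYconj} for a link complement $M_\Gamma$ of volume $4\vol(P_\Gamma)$, and he proved both statements for an infinite family of graphs with octahedral geometry. We know of no earlier sharp lower bound when $\Gamma$ is, for instance, the dodecahedron. Our main result gives one for every $\Gamma$.

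\begin{thmA}
For every simple polyhedral graph $\Gamma$ there is a constant $C$ such that, for all large odd $r$,
\[
TV_r(M_\Gamma)\ \ge\ r^{-C}\exp\Big(\frac{r}{2\pi}\vol(M_\Gamma)\Big).
\]
\end{thmA}

It is deduced from the following statement, which allows all hyperideal dihedral angles.

\begin{thmB}
Let $P$ be a simple hyperideal polyhedron with $1$-skeleton $\Gamma$ and dihedral angles $\alpha_e\ge0$. There are admissible colorings $c_r$ with $c_r(e)=\frac{r}{2\pi}(\pi+\alpha_e)+O(1)$ such that
\[
\liminf_{r\to\infty}\frac{2\pi}{r}\log|\langle\Gamma,c_r\rangle^U|\ \ge\ \vol(P).
\]
If some $\alpha_e$ is zero, then one can arrange that $|\langle\Gamma,c_r\rangle^U|\ge r^{-C}e^{r\vol(P)/2\pi}$ for large $r$.
\end{thmB}

Thus the constant in Belletti's conjecture cannot be lowered for any simple polyhedron, and his conjectured upper bound now implies Conjecture \ref{CYconj} for every $M_\Gamma$. The lower bound also passes to manifolds with arbitrarily many hyperbolic pieces (Corollary \ref{doubles}).

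These results fall short of the two conjectures in two respects. We do not prove the upper bounds. Moreover, the colorings in Theorem \ref{poly} are only located up to a bounded error.

We never estimate the cancellation in the state sum. We write the spin network as a sum $\sum_hF(h)$ over height functions, and we integrate an analytic continuation of $1/F$ in the imaginary direction. This integral is at most about $e^{-r\vol/2\pi}$, by a convexity estimate. We then prove an exact identity of the form
\[
\sum_\nu(\text{sum of $F$ with an insertion})\cdot(\text{integral of $1/F$ with an insertion})=\pm(r/2)^m,
\]
with boundedly many terms. So one of the sums is large. Finally, the insertions in the sums can be absorbed into bounded changes of the colors.

Several ideas are borrowed. The identity is a difference analogue of the twisted period relations of Cho and Matsumoto \cite{CM}; compare Tarasov and Varchenko \cite{TaV}. The integral is of the type studied by Bazhanov, Mangazeev and Sergeev \cite{BMS}, and its exponent is the circle pattern functional of \cite{Ri,BS}. Related exponentially decaying invariants of $3$-manifolds are studied in \cite{LMSWY}.

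Section \ref{family} describes the polyhedra and the manifolds $M_\Gamma$. Section \ref{heights} derives the sum over height functions and relates it to the Turaev--Viro invariants. The theorems are proved in Section \ref{proofs}, and Section \ref{future} lists some open questions.

\section{Link family}\label{family}

Throughout, $\Gamma$ is a \emph{simple polyhedral graph}, that is, a $3$-connected trivalent planar graph. A \emph{corner} of $\Gamma$ is a face together with one of its vertices. We write $\Lambda(x)=-\int_0^x\log|2\sin t|\,dt$ for the Lobachevsky function, which is odd and $\pi$-periodic.

\subsection{Hyperideal polyhedra}

We identify a hyperideal polyhedron with its truncation.

\begin{definition}
A \emph{hyperideal polyhedron} with $1$-skeleton $\Gamma$ is a convex polyhedron $P\subset\mathbb H^3$ of finite volume which has one face for each face of $\Gamma$ and one triangle for each vertex of $\Gamma$. Each triangle meets the three adjacent faces at right angles. The two faces along an edge $e$ of $\Gamma$ meet at an angle $\alpha_e\in[0,\pi)$, where $\alpha_e=0$ means that $e$ is shrunk to an ideal vertex.
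\end{definition}

Let $v$ be a vertex whose edges have angles $\alpha_1,\alpha_2,\alpha_3$. These are also the angles of the triangle at $v$, so their sum is less than $\pi$. Extend the three edges beyond the triangle to their ideal endpoints. The convex hull of the triangle and these endpoints is half of an ideal prism. At the corner $s$ between the first two edges, the prism has dihedral angle
\[
\beta_s=\tfrac12(\pi-\alpha_1-\alpha_2+\alpha_3)\in(0,\pi).
\]
By a formula of Leibon \cite{Le} (see also \cite{Sp}), the whole prism has volume
\begin{equation}\label{prism}
V_v=\sum_{j=1}^3\Lambda(\alpha_j)+\sum_{s\text{ corner at }v}\Lambda(\beta_s)+\Lambda\Big(\frac{\pi-\alpha_1-\alpha_2-\alpha_3}{2}\Big).
\end{equation}
Attach all the half prisms to $P$. The result is an ideal polyhedron $Q$, which is convex because its dihedral angles are less than $\pi$, and
\begin{equation}\label{PQ}
\vol(Q)=\vol(P)+\frac12\sum_vV_v .
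\end{equation}

The faces of $Q$ correspond to the faces and the vertices of $\Gamma$. We call them \emph{regions}. Suppose now that $\alpha_{e_0}=0$ for some edge $e_0$. The two faces of $\Gamma$ along $e_0$ are the \emph{outer} regions, and all other regions are \emph{inner}. A \emph{side} is a corner of $\Gamma$ or an edge $e\ne e_0$. Every side $s$ separates two regions and has an angle $\beta_s$, where $\beta_e=\alpha_e$ for an edge.

\begin{lem}\label{angles}
There are numbers $\varphi_{s,f}\ge0$, one for each side $s$ and each region $f$ along $s$, with the following properties.
\begin{enumerate}
\item[(i)] If $s$ separates $f$ and $f'$, then $\varphi_{s,f}+\varphi_{s,f'}=\beta_s$.
\item[(ii)] For every inner region $f$, $\ \sum_s\varphi_{s,f}=\pi$.
\item[(iii)] $\sum_{s,f}\Lambda(\varphi_{s,f})=\vol(Q)$.
\item[(iv)] From every inner region there is a simple path to an outer region which leaves each of its regions $f$ through a corner $s$ with $\varphi_{s,f}>0$.
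\end{enumerate}
\end{lem}

\begin{proof}
This is the standard description of ideal polyhedra by circle patterns \cite{Ri,BS}. In the upper half-space model, put the ideal vertex $e_0$ at infinity. Four regions become vertical: the outer ones, and the triangles at the two ends of $e_0$.

Any other region $f$ projects to a polygon inscribed in a circle. Let $\varphi_{s,f}>0$ be half of the central angle of the arc cut off by $s$. These numbers add up to $\pi$, and the part of $Q$ above $f$ has volume $\sum_s\Lambda(\varphi_{s,f})$. Along a side between two such regions, the two numbers add up to the dihedral angle. Along a side between $f$ and a vertical region, $\varphi_{s,f}$ equals the dihedral angle, and we give the vertical region the number $0$. An edge with $\alpha_e=0$ gets $0$ twice.

There remain the four vertical corners. At each of them give $\beta_s$ to the triangle and $0$ to the outer region. The two vertical corners of one triangle have angles adding up to $\pi-\alpha_{e_0}=\pi$. So (ii) holds for that triangle, and these corners contribute nothing to (iii).

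For (iv), follow a shortest path through corners to a vertical region. If this region is a triangle, add one step through a vertical corner.
\end{proof}

\subsection{Manifold construction}

By the Koebe--Andreev--Thurston theorem \cite[Chapter 13]{Th}, $\Gamma$ is the $1$-skeleton of a hyperideal polyhedron $P_\Gamma$ with all $\alpha_e=0$. It is a right-angled ideal polyhedron.

Remove from $S^3$ a small ball around each vertex of $\Gamma$, and double the result along its boundary spheres. This gives a connected sum $N_\Gamma$ of copies of $S^1\times S^2$. The edges of $\Gamma$ double to a link $L_\Gamma\subset N_\Gamma$.

\begin{definition}
The manifold $M_\Gamma$ is the exterior of $L_\Gamma$ in $N_\Gamma$.
\end{definition}

The doubling spheres and the plane of $\Gamma$ cut $M_\Gamma$ into four copies of $P_\Gamma$. Hence $M_\Gamma$ is hyperbolic and $\vol(M_\Gamma)=4\vol(P_\Gamma)$; compare \cite[Section 5]{Be}.

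\begin{remark}
The manifold $M_\Gamma$ is also the exterior of a link in $S^3$. Remove a ball neighborhood of a spanning tree of $\Gamma$ and double what is left. The link consists of the doubles of the other edges, together with the meridians of the tree edges on the doubling sphere.
\end{remark}

\section{The Turaev--Viro invariants from the perspective of height functions}\label{heights}

From now on $r$ is large and odd, and $n=r/2$, so that $q=e^{i\pi/n}$. The letter $C$ denotes constants that do not depend on $r$. Put
\[
\{z\}=2\sin\frac{\pi z}{n},\qquad [j]=\frac{\{j\}}{\{1\}},\qquad \{k\}!=\prod_{j=1}^k\{j\},\qquad \qb kp=\frac{\{k\}!}{\{p\}!\,\{k-p\}!}.
\]
For integers $0<j<r$ we have $1/r\le|\{j\}|\le2$. Comparison with an integral gives
\begin{equation}\label{stirling}
\log|\{k\}!|=-\frac n\pi\Lambda\Big(\frac{\pi k}{n}\Big)+O(\log r),\qquad 0\le k<r.
\end{equation}

\subsection{Spin networks}

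We use the Kauffman bracket at $A=e^{\pi i/r}$, so that a circle has value $-q-q^{-1}$. Our reference for recoupling theory is \cite{MV}.

A coloring $c$ of the edges of $\Gamma$ by $0,\dots,r-2$ is \emph{admissible} if the three colors at each vertex satisfy the triangle inequalities and have an even sum which is at most $2r-4$. Replace each edge $e$ by $c(e)$ parallel strands carrying a Jones--Wenzl projector, drawn as a box, and join the strands without crossings at the vertices. The bracket of this diagram is $\langle\Gamma,c\rangle$. At a vertex $v$ with colors $a_1,a_2,a_3$, the three corners carry bundles of $k_1,k_2,k_3$ strands, where $k_3=(a_1+a_2-a_3)/2$ and so on. The theta graph with these colors has value
\begin{equation}\label{theta}
\theta_v=\pm\frac{\{k_1+k_2+k_3+1\}!\,\{k_1\}!\,\{k_2\}!\,\{k_3\}!}{\{1\}\,\{a_1\}!\,\{a_2\}!\,\{a_3\}!}.
\end{equation}
The \emph{unitary spin network} is $\langle\Gamma,c\rangle^U=\langle\Gamma,c\rangle\prod_v|\theta_v|^{-1/2}$. For the tetrahedral graph $K_4$ it is the quantum $6j$-symbol, up to a phase. We need the following special case of \cite[Theorem A.1]{BDKY}.

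\begin{thm}[\cite{BDKY}]\label{sixj}
Let $T$ be a hyperideal tetrahedron with angles $\alpha_e\ge0$, and let $c_r$ be admissible colorings with $2\pi c_r(e)/r\to\pi+\alpha_e$. Then $\frac{2\pi}r\log|\langle K_4,c_r\rangle^U|\to\vol(T)$.
\end{thm}

\subsection{A sum over height functions}\label{sumsec}

Fix $P$ with $\alpha_{e_0}=0$. Let $c(e)$ be a multiple of $4$ nearest to $n(\pi+\alpha_e)/\pi$. This coloring is admissible for large $r$. Let $k_s$ be the number of strands at a corner $s$, and let $k_e=c(e)$ for an edge. Put $\delta_s=1$ for corners and $\delta_s=-1$ for edges. All $k_s$ are even, and
\begin{equation}\label{ks}
\frac{\pi k_s}{n}=\pi-\delta_s\beta_s+O(1/r).
\end{equation}

Cut the edge $e_0$ at its box and draw the resulting tangle $\mathcal T$ in a vertical strip, with the outer regions on the left and on the right. Number the inner regions $1,\dots,m$ in order of decreasing distance from the outer regions, distance being measured through corners. Then
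\begin{equation}\label{order}
\text{region $j$ shares a corner with an outer region or with a region $j'>j$.}
\end{equation}

A \emph{height function} is a vector $h\in\Z^m$, extended by $0$ on the outer regions. For a side $s$ between $f$ and $f'$, taken in a fixed order, put $h_s=h_f-h_{f'}$. Given real numbers $\omega_1,\dots,\omega_m$, define
\begin{equation}\label{F}
F(h)=\exp\Big(i\sum_j\omega_jh_j\Big)\prod_s\qb{k_s}{k_s/2+h_s}^{\delta_s}
\end{equation}
if $|h_s|\le k_s/2$ at every corner, and $F(h)=0$ otherwise. The inequalities at the corners imply those at the edges, so $F$ is well defined.

We expand diagrams as sums over orientations of their strands. An oriented arc that turns counterclockwise through a total angle $\vartheta$ has weight $e^{i\gamma\vartheta}$, where $\gamma=\frac12+\frac1{2n}$. This gives a circle the correct value $2\cos2\pi\gamma=-q-q^{-1}$.

In a vertical cable of $a$ strands, number the strands $t=1,\dots,a$ from right to left. Write $\varepsilon_t=1$ for an upward strand and $\varepsilon_t=-1$ for a downward strand. Define the vectors
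\[
w_p=\sum_{\varepsilon\text{ with $p$ strands up}}\exp\Big(i\sum_t\varepsilon_t\psi_t\Big)\,\varepsilon,\qquad \psi_t=\Big(t-\frac{a+1}2\Big)\frac{\pi}{2n}.
\]
A cap on two adjacent strands kills $w_p$, since its two orientations contribute $i$ and $-i$. Likewise cups kill the transpose $w_p^T$. The $q$-binomial theorem gives $w_p^Tw_p=\qb ap$. Hence, as in \cite{FK}, the Jones--Wenzl projector is
\begin{equation}\label{JW}
\sum_{p=0}^a\qb ap^{-1}w_p\,w_p^T .
\end{equation}

\begin{prop}\label{sum}
Let $w=w_{c(e_0)/2}$. There are real numbers
\begin{equation}\label{omega}
\omega_j=\sum_{s\text{ side of }j}\beta_s-2\pi+O(1/r)
\end{equation}
such that $w^T\mathcal Tw=\sum_hF(h)$. The term $F(h)$ collects the orientations for which the net flux across each side is twice the height on its left minus twice the height on its right.
\end{prop}

\begin{proof}
Number the legs on each of the two ends of a box counterclockwise around the box. By \eqref{JW}, leg $t$ contributes $e^{i\psi_t}$ if it points away from the box and $e^{-i\psi_t}$ otherwise. The box itself conserves flux and contributes an inverse binomial. So a strand oriented from leg $t$ to leg $t'$, with turning $\vartheta$, has weight $e^{iX}$ with $X=\psi_t-\psi_{t'}+\gamma\vartheta$. Reversing the strand changes the sign of $X$.

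Go counterclockwise around a bounded component of the complement of the strands. At each box one of two things happens. We may pass between adjacent legs at one end, which contributes $-\pi/2n$ to the sum of the $X$ and a turn of $\pi$. Or we may pass along the side of a box of size $a$, which contributes $(a-1)\pi/2n$ and no turn. The total turning is $2\pi$. If there are $l$ passages of the first kind, then
\begin{equation}\label{GB}
\sum X=(2-l)\pi\gamma-\frac{l\pi}{2n}+\sum_{\text{second kind}}\frac{(a-1)\pi}{2n}.
\end{equation}

Apply \eqref{GB} to the gap between two adjacent strands of a bundle, where $l=2$. It shows that $X$ drops by $\pi/n$ from each strand to its right-hand neighbor. By the $q$-binomial theorem, the orientations of a bundle of $k$ strands with $p$ of them forward have total weight $\qb kpe^{i(2p-k)\overline X}$. Here $\overline X$ is the value of $X$ on the leftmost strand minus $(k-1)\pi/2n$.

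The fluxes $2p-k$ are even and are conserved at the boxes, and the flux through $w$ is zero. So they come from a unique height function, as in the statement. This yields \eqref{F}, with $\omega_j$ equal to twice the sum of the $\overline X$ around region $j$. By \eqref{GB}, with $l=0$ for a face and $l=3$ for a vertex, this number is
\[
2\pi+\frac{\pi}{n}\Big(2+\sum_{\text{edges}}k_e-\sum_{\text{corners}}k_s\Big)\qquad\text{or}\qquad-\pi-\frac\pi n\Big(1+\sum_{\text{corners}}k_s\Big),
\]
respectively. By \eqref{ks}, both are congruent to $\sum\beta_s+O(1/r)$ modulo $2\pi$. Only $\omega_j$ modulo $2\pi$ matters in \eqref{F}, so we may choose it as in \eqref{omega}.
\end{proof}

Put $x_j=q^{2h_j}$ and, for $\nu\in\Z^m$, let $Z_\nu=\sum_hx^\nu F(h)$. The next lemma absorbs the insertion $x^\nu$. It is important that the exponents are nonnegative.

\begin{lem}\label{absorb}
For each $\nu\in\Z_{\ge0}^m$ there is a constant $C$ such that
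\[
|Z_\nu|\le r^C\max_{c'}|\langle\Gamma,c'\rangle|,
\]
where $c'$ runs over the admissible colorings with $|c'(e)-c(e)|\le C$ for all $e$.
\end{lem}

\begin{proof}
\textbf{Step 1: The insertion is a tangle.}
Let $U$ be the cup-cap diagram and consider the crossing $A\cdot\mathrm{id}+A^{-1}U$. In the orientation model it has weight $A$ on parallel strands and weight $A^{-1}$ when it exchanges opposite orientations. Its diagonal entry at the state (down, up) is $A-A^{-1}q=0$.

Draw a generic horizontal segment from the left outer region to region $j$. Add a new strand, colored $1$, which starts on the left, encircles the strands that meet the segment, and returns, with all its crossings of the above type. Orient both of its ends downward.

By the vanishing entry, the new strand stays oriented downward on its way out. If it changed orientation on the way back, it could not change again. So it is oriented downward at every crossing. It therefore multiplies each state by $A^{-2\sum\varepsilon}$, where $\sum\varepsilon=-2h_j$ is the upward flux through the segment. This factor is $x_j$.

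Add $\nu_j$ such arcs for each $j$, at different levels. Up to a phase, $Z_\nu$ is a matrix entry of the resulting tangle $\mathcal T'$, taken between the vectors $w$.

\textbf{Step 2: Fusion.}
Let $\Theta$ be obtained from $\Gamma$ by replacing each vertex with a triangle, and color the new edges by the numbers $k_s$. Then $\mathcal T'$ consists of $\Theta$, cut open at $e_0$, together with arcs colored $1$ in its complement. The arcs do not depend on $r$. The exterior of $\Theta$ is a handlebody. By general position the arcs miss its spine, so they can be pushed into a regular neighborhood of $\Theta$.

Now fuse the arcs into the edges of $\Theta$, as in the computation of curve operators \cite{De}. This takes a bounded number of steps. Each step is a skein relation, or a fusion, twist, bigon or triangle identity of \cite{MV} in which one color is $1$. The coefficients of these identities are powers of $A$ and ratios of boundedly many quantum integers $[j]$. All these have $0<j<r$, because the half-sums of the colors at the vertices stay below $r$ by a fixed multiple of $r$. So the coefficients are at most $r^C$.

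We obtain $\mathcal T'$ as a sum of boundedly many terms
\[
(\text{coefficient})\cdot\frac{\langle\Theta,c''\rangle}{[c''(e_0)+1]}\cdot\mathcal S .
\]
Here $c''$ is within bounded distance of the original coloring of $\Theta$, and $\mathcal S$ is a single edge with boundedly many strands colored $1$ attached to it. By \eqref{JW}, each vertex of $\mathcal S$ acts on the vectors $w_p$ by phases and ratios of quantum integers. Also $|w^Tw|\le r^C$ by \eqref{stirling}, since $c(e_0)=n+O(1)$. Hence $|Z_\nu|\le r^C\max|\langle\Theta,c''\rangle|$.

\textbf{Step 3: Removing the triangles.}
We have $\langle\Theta,c''\rangle=\langle\Gamma,c'\rangle\prod_v\mathrm{Tet}_v/\theta_v$, where $c'$ is the restriction of $c''$ and $\mathrm{Tet}_v$ is a tetrahedral coefficient. Each outer color of the triangle at $v$ is within $O(1)$ of the sum of the two adjacent inner colors. So the sum defining $\mathrm{Tet}_v$ in \cite{MV} has boundedly many terms. Each term agrees with \eqref{theta} up to bounded shifts in the arguments of the factorials and up to factorials of bounded integers. Thus $|\mathrm{Tet}_v/\theta_v|\le r^C$.
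\end{proof}

\subsection{Relating the quantum invariants}

\begin{prop}\label{TV}
There is a constant $C$ such that $TV_r(M_\Gamma)\ge r^{-C}|\langle\Gamma,c\rangle^U|^4$ for every admissible coloring $c$.
\end{prop}

\begin{proof}
The edges with odd colors form disjoint cycles. Replacing $c(e)$ by $r-2-c(e)$ on them amounts to fusing the cycles with the invertible color $r-2$, and it does not change $|\langle\Gamma,c\rangle^U|$. So we may assume that all colors are even and use the $SO(3)$ theory of \cite{BHMV}.

By \cite{DKY,BDKY}, $TV_r(M_\Gamma)$ is a positive constant times $\sum_c|RT_r(N_\Gamma,L_\Gamma,c)|^2$, where $RT_r$ is the relative Reshetikhin--Turaev invariant. Cut $N_\Gamma$ along the $V$ doubling spheres. The state space of the sphere at $v$ is spanned by the trivalent vertex, whose pairing with itself is $\eta\theta_v$, where $\eta=\frac2{\sqrt r}\sin\frac{2\pi}r$. Therefore
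\[
|RT_r(N_\Gamma,L_\Gamma,c)|=\eta^{2-V}|\langle\Gamma,c\rangle^U|^2,
\]
as in \cite[Section 5]{Be}.
\end{proof}

\section{Proof of Theorems \ref{main} and \ref{poly}}\label{proofs}

We first restate the two results.

\begin{thm}\label{main}
For every simple polyhedral graph $\Gamma$ there is a constant $C$ such that $TV_r(M_\Gamma)\ge r^{-C}e^{r\vol(M_\Gamma)/2\pi}$ for all large odd $r$.
\end{thm}

\begin{thm}\label{poly}
Let $P$ be a simple hyperideal polyhedron with $1$-skeleton $\Gamma$ and dihedral angles $\alpha_e\ge0$. There are admissible colorings $c_r$ with $c_r(e)=\frac r{2\pi}(\pi+\alpha_e)+O(1)$ such that
\[
\liminf_{r\to\infty}\frac{2\pi}r\log|\langle\Gamma,c_r\rangle^U|\ge\vol(P).
\]
If some $\alpha_e$ is zero, then one can arrange that $|\langle\Gamma,c_r\rangle^U|\ge r^{-C}e^{r\vol(P)/2\pi}$ for large $r$.
\end{thm}

We keep the notation of Subsection \ref{sumsec}. The reciprocal of a quantum binomial has an elementary continuation,
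\[
g_k(z)=(-1)^k\,\frac{n\prod_{t=0}^k\{z-t\}}{2\sin(\pi z)\,\{k\}!}.
\]
It satisfies
\begin{equation}\label{grec}
g_k(p)=\qb kp^{-1}\quad(p=0,\dots,k),\qquad\{k-z\}\,g_k(z+1)=\{z+1\}\,g_k(z).
\end{equation}
For $y\in\mathbb C^m$, extended by $0$ on the outer regions, define
\[
G(y)=\exp\Big(-i\sum_j\omega_jy_j\Big)\prod_sg_{k_s}(k_s/2+y_s)^{\delta_s}.
\]
Then $F(0)G(0)=1$. Put
\[
\xi_j=q^{2y_j},\qquad \tau_j=\frac\pi n\operatorname{Im}y_j,\qquad \|\tau\|=\sum_j|\tau_j|,\qquad \mathbf 1=(1,\dots,1).
\]
Note that $|\xi_j|=e^{-2\tau_j}$. Let $\mathcal U$ be the tube where $|\operatorname{Re}y_j|\le1$ for all $j$.

The proof uses two lemmas. The first says that $G$ is small.

\begin{lem}\label{decay}
For large $r$ the function $G$ is holomorphic on $\mathcal U$. Given $B\ge0$, for every sufficiently large integer $D$ there is a constant $C$ such that
\[
|\xi^{-D\mathbf 1}G(y)|\le r^C\exp\Big(-\frac n\pi\vol(Q)-B\|\tau\|\Big),\qquad y\in\mathcal U .
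\]
\end{lem}

\begin{proof}
\textbf{Step 1: One factor.}
Let $k=\kappa n/\pi+O(1)$ with $0<\kappa<2\pi$, and consider the strip $|\operatorname{Re}z-k/2|\le3$. There the zeros of $\sin\pi z$ cancel those of the numerator of $g_k$. All other zeros of the numerator have real part at least $n$ or at most $k-n$. So $g_k$ has no zeros or poles in the strip.

With $\tau=\pi\operatorname{Im}z/n$, we claim that in the strip
\begin{equation}\label{gest}
\log|g_k(z)|=\frac n\pi\Big(\Lambda(\kappa)-\pi|\tau|+\int_{-\kappa/2}^{\kappa/2}\log|2\sin(t+i\tau)|\,dt\Big)+O(\log r+|\tau|).
\end{equation}
If $z$ is at distance at least $1/2$ from the integers, then $\log|2\sin\pi z|=n|\tau|+O(1)$. In that case \eqref{gest} follows from \eqref{stirling} and from comparing the logarithm of the product with an integral. For the remaining $z$ it follows from the maximum principle for the harmonic function $\log|g_k|$.

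For $0\le\beta<\pi$ put
\[
\mu_\beta(\tau)=\Lambda(\beta)+\int_{-\beta/2}^{\beta/2}\log|2\cos(t+i\tau)|\,dt .
\]
Since $\int_0^\pi\log|2\sin(t+i\tau)|\,dt=\pi|\tau|$, the expression in large parentheses in \eqref{gest} equals $-\mu_\beta(\tau)$ when $\kappa=\pi-\beta$, and $+\mu_\beta(\tau)$ when $\kappa=\pi+\beta$. By \eqref{ks} and \eqref{omega}, we get
\begin{equation}\label{Gest}
\log|G(y)|\le-\frac n\pi S(\tau)+C\log r+C_1\|\tau\|
\end{equation}
on $\mathcal U$, where
\[
S(\tau)=\sum_s\mu_{\beta_s}(\tau_s)-\sum_j\Big(\sum_{s\text{ side of }j}\beta_s-2\pi\Big)\tau_j .
\]

\textbf{Step 2: Convexity.}
If $\varphi,\varphi'\ge0$ and $\varphi+\varphi'=\beta$, then
\begin{equation}\label{legendre}
\mu_\beta(\tau)\ge\Lambda(\varphi)+\Lambda(\varphi')-(\varphi-\varphi')\tau .
\end{equation}
To see this, use the $q$-binomial theorem at an auxiliary root $e^{i\pi/N}$:
\[
\prod_{t=1}^b2\cos\Big(\Big(t-\frac{b+1}2\Big)\frac\pi N+i\tau\Big)=\sum_{p=0}^b\qb bp_{e^{i\pi/N}}e^{(b-2p)\tau}.
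\]
For $b<N$ all terms on the right are positive. Keep one of them, take logarithms, and let $N\to\infty$ with $\pi b/N\to\beta$ and $\pi p/N\to\varphi$. This gives \eqref{legendre}.

Apply \eqref{legendre} to every side, with the numbers $\varphi_{s,f}$ of Lemma \ref{angles}. By (i) and (ii) the terms linear in $\tau$ cancel. By (iii) we obtain $S(\tau)\ge\vol(Q)$.

Next fix an inner region $j$ and take the path given by (iv). At each step, move a small fixed amount $\epsilon$ of angle from the region being left to the region being entered. Applying \eqref{legendre} with the modified numbers adds a telescoping sum, and gives
\[
S(\tau)\ge\vol(Q)-C_0+2\epsilon\,\tau_j
\]
for a constant $C_0$. Take a convex combination of the two bounds, with weight $K/n$ on the second. For any fixed $K$ and large $r$ this gives
\begin{equation}\label{coercive}
nS(\tau)\ge n\vol(Q)-KC_0+2K\epsilon\max(0,\tau_1,\dots,\tau_m).
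\end{equation}

\textbf{Step 3: Conclusion.}
We have $\log|\xi^{-D\mathbf 1}|=2D\sum_j\tau_j$. If $2D\ge C_1+B$, then
\[
C_1|\tau_j|+2D\tau_j\le-B|\tau_j|+(C_1+B+2D)\max(0,\tau_j).
\]
Choose $K$ with $2K\epsilon\ge\pi m(C_1+B+2D)$, and combine \eqref{Gest} with \eqref{coercive}.
\end{proof}

The second lemma is the exact identity. Let $\mathcal Y$ be the product of the $m$ lines $\operatorname{Re}y_j=-\frac12$.

\begin{lem}\label{identity}
There are a finite set $\mathcal N\subset\Z^m$ and a constant $B_0$, both independent of $r$, and holomorphic functions $\rho_\nu$ on $\mathcal U$ with $|\rho_\nu(y)|\le Ce^{B_0\|\tau\|}$, with the following property. For every sufficiently large $D$ and all large $r$,
\begin{equation}\label{period}
\sum_{\nu\in\mathcal N}Z_{\nu+D\mathbf 1}\int_{\mathcal Y}\rho_\nu(y)\,\xi^{-D\mathbf 1}G(y)\,dy=\pm n^m .
\end{equation}
\end{lem}

\begin{proof}
\textbf{Step 1: Difference equations.}
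Let $\ell$ run over the affine forms $k_s/2\pm h_s$, two for each side. We call $1-q^{2\ell+2t}$, with $t\in\Z$, a \emph{linear factor}. It is a Laurent polynomial in $x$, $q$ and the $q^{k_s}$. Let $\mathbf e_j$ be the $j$-th coordinate vector. By \eqref{F},
\begin{equation}\label{Frec}
R_j^-(x)\,F(h+\mathbf e_j)=e^{i\omega_j}R_j^+(x)\,F(h).
\end{equation}
Here $R_j^\pm$ is a monomial times one linear factor, with $t\in\{0,1\}$, for each side of region $j$.

Equation \eqref{Frec} holds for all $h\in\Z^m$. Indeed, if exactly one of $h$ and $h+\mathbf e_j$ lies in the support of $F$, then the factor belonging to some corner vanishes on the corresponding side of the equation. By \eqref{grec}, $G$ satisfies the reciprocal equation
\[
e^{i\omega_j}R_j^+(\xi)\,G(y+\mathbf e_j)=R_j^-(\xi)\,G(y).
\]

Let $\mathcal R$ be the ring of Laurent polynomials over $\Z$ in $\xi$, $q$ and the $q^{k_s}$, all treated as indeterminates, with the linear factors in $\xi$ inverted. By \eqref{ks}, the real part of $\pi(\ell(y)+t)/n$ on $\mathcal U$ tends to a point of $(0,\pi)$ as $r\to\infty$. So each linear factor is bounded away from zero on $\mathcal U$. Thus any fixed element of $\mathcal R$ specializes to a holomorphic function on $\mathcal U$ that is bounded by $Ce^{C\|\tau\|}$.

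Put $\Phi=F(h)G(y)$, and let $T_j$ shift both $h$ and $y$ by $\mathbf e_j$. Formally,
\begin{equation}\label{TPhi}
T_j\Phi=\frac{R_j^+(x)\,R_j^-(\xi)}{R_j^-(x)\,R_j^+(\xi)}\,\Phi .
\end{equation}
For $0\le d\le m$ define
\[
\Delta_d(x)=\prod_\ell\ \prod_{|t|\le m+1-d}(1-q^{2\ell(h)+2t})^{m-d},\qquad \mathcal L_d=\Delta_d(x)\,\mathcal R[x^{\pm1}]\,\Phi .
\]
Each $\mathcal L_d$ is a free module of rank one over $\mathcal R[x^{\pm1}]$, and $\mathcal L_d\subset\mathcal L_{d+1}$. For $d<m$ the polynomial $T_j\Delta_d$ is divisible by $R_j^-\Delta_{d+1}$. So \eqref{TPhi} defines commuting maps $T_j\colon\mathcal L_d\to\mathcal L_{d+1}$. By \eqref{Frec}, these formal maps agree with the actual shifts of the corresponding functions of $(h,y)$.

\textbf{Step 2: A Koszul complex.}
Put $u_j=1-x_j/\xi_j$. These elements are invariant under every $T_{j'}$, and they form a regular sequence in $\mathcal R[x^{\pm1}]$. Introduce anticommuting variables $\zeta_j$ and $\chi_j$, and the anticommuting differentials
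\[
\nabla=\sum_j\zeta_j(T_j-1),\qquad\partial=\sum_ju_j\frac{\partial}{\partial\chi_j}.
\]
With coefficients in $\mathcal L_d$, the differential $\partial$ is exact in positive $\chi$-degree. Its image in $\chi$-degree zero consists of the elements that vanish at $x=\xi$.

Let $\Omega_0=\Delta_0(x)\Delta_0(\xi)^{-1}\Phi$. By \eqref{TPhi}, both $\Omega_0/\Phi$ and $T_j\Omega_0/\Phi$ equal $1$ at $x=\xi$. Since $\Delta_1(\xi)$ is a unit, $\nabla\Omega_0=\partial\Omega_1$ for some $\Omega_1$ with coefficients in $\mathcal L_1$.

If $\nabla\Omega_{d-1}=\partial\Omega_d$, then $\partial\nabla\Omega_d=-\nabla^2\Omega_{d-1}=0$. By induction we find $\Omega_d$, of degree $d$ in both $\zeta$ and $\chi$ and with coefficients in $\mathcal L_d$, such that
\begin{equation}\label{zigzag}
\partial\Omega_d=\nabla\Omega_{d-1},\qquad1\le d\le m .
\end{equation}
This construction is carried out once, over indeterminates, so it does not depend on $r$. Write the only coefficient of $\Omega_m$ as $\sum_{\nu\in\mathcal N}x^\nu\rho_\nu\Phi$ with $\rho_\nu\in\mathcal R$.

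Now multiply every $\Omega_d$ by $(x/\xi)^{D\mathbf 1}$. This factor is invariant under the shifts, so \eqref{zigzag} still holds. By Lemma \ref{decay}, for large $D$ all coefficients of all the $\Omega_d$ now decay exponentially on $\mathcal U$. Let $\sigma_d$ be the coefficient of $\zeta_1\cdots\zeta_d\chi_1\cdots\chi_d$ in $\Omega_d$.

\textbf{Step 3: Residues.}
Define a functional $I_d$ as follows. Set $h_j=y_j=0$ for $j>d$, sum over $h_1,\dots,h_d\in\Z$, and integrate $y_1,\dots,y_d$ over the line with real part $-\frac12$. The sum is finite. Up to sign, $I_m(\sigma_m)$ is the left side of \eqref{period}, while $I_0(\sigma_0)=F(0)G(0)=1$. It remains to show that
\begin{equation}\label{step}
I_d(\sigma_d)=\pm n\,I_{d-1}(\sigma_{d-1}).
\end{equation}

On the domain of $I_d$ we have $u_j=0$ for $j>d$. So the coefficient of $\zeta_1\cdots\zeta_d\chi_1\cdots\chi_{d-1}$ in \eqref{zigzag} reads
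\[
u_d\,\sigma_d=\pm(T_d-1)\sigma_{d-1}+\sum_{j<d}(T_j-1)\sigma'_j
\]
for certain coefficients $\sigma_j'$ of $\pm\Omega_{d-1}$.

By \eqref{order}, region $d$ shares a corner $s$ with a region of height $0$. Hence $|h_d|\le k_s/2<n/2$ on the support of $F$. The function $u_d$ vanishes exactly when $y_d-h_d\in n\Z$. In the strip $|\operatorname{Re}y_d|\le\frac12$ this happens only for $h_d=y_d=0$.

We may therefore divide by $u_d$ and apply $I_d$. For $j<d$ we have $I_d\big((T_j-1)(\sigma_j'/u_d)\big)=0$: reindex the sum over $h_j$ and move the line of integration of $y_j$, which crosses no pole. For $j=d$ the same manipulation leaves the difference between the integrals over $\operatorname{Re}y_d=\frac12$ and $\operatorname{Re}y_d=-\frac12$. This difference comes from the single pole at $h_d=y_d=0$, where $1/u_d$ has residue $n/2\pi i$. This proves \eqref{step}.
\end{proof}

We can now prove the theorems.

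\begin{proof}[Proof of Theorem \ref{poly}]
\textbf{Step 1: Some angle is zero.}
Apply Lemma \ref{decay} with $B=B_0+1$. Take $D$ so large that Lemma \ref{identity} applies and that $\nu+D\mathbf 1$ has nonnegative entries for all $\nu\in\mathcal N$. Each integral in \eqref{period} is then at most $r^Ce^{-n\vol(Q)/\pi}$ in absolute value. So for some $\nu\in\mathcal N$,
\[
|Z_{\nu+D\mathbf 1}|\ge r^{-C}e^{n\vol(Q)/\pi}.
\]
By Lemma \ref{absorb} there is an admissible coloring $c_r$, within bounded distance of $c$, such that
\[
|\langle\Gamma,c_r\rangle|\ge r^{-C}e^{n\vol(Q)/\pi}.
\]
For this coloring, \eqref{stirling}, \eqref{theta} and \eqref{ks} give $\log|\theta_v|=\frac n\pi V_v+O(\log r)$, with $V_v$ as in \eqref{prism}. Hence by \eqref{PQ},
\[
|\langle\Gamma,c_r\rangle^U|\ge r^{-C}\exp\Big(\frac n\pi\Big(\vol(Q)-\frac12\sum_vV_v\Big)\Big)=r^{-C}e^{r\vol(P)/2\pi}.
\]

\textbf{Step 2: The general case.}
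Choose a vertex $v$, with angles $\alpha_1,\alpha_2,\alpha_3$. Let $T$ be the hyperideal tetrahedron that has these angles at one vertex and angle $0$ on its other three edges. Glue $T$ to $P$ along the triangle at $v$.

The result is a hyperideal polyhedron $P'$ with $\vol(P')=\vol(P)+\vol(T)$. Its $1$-skeleton $\Gamma'$ is obtained by replacing $v$ with a triangle, and the three new edges have angle $0$. Let $c_r'$ be the colorings of $\Gamma'$ given by Step 1, and let $c_r$ and $c_r''$ be the induced colorings of $\Gamma$ and $K_4$. The triangle identity gives
\[
|\langle\Gamma',c_r'\rangle^U|=|\langle\Gamma,c_r\rangle^U|\cdot|\langle K_4,c_r''\rangle^U| .
\]
The left side has growth rate at least $\vol(P')$. By Theorem \ref{sixj}, the last factor has growth rate $\vol(T)$. The claim follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Apply Theorem \ref{poly} to $P_\Gamma$, whose angles are all zero. By Proposition \ref{TV},
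\[
TV_r(M_\Gamma)\ge r^{-C}e^{4r\vol(P_\Gamma)/2\pi},
\]
and $4\vol(P_\Gamma)=\vol(M_\Gamma)$.
\end{proof}

\begin{cor}\label{doubles}
Let $M$ be obtained from $M_\Gamma$ by doubling finitely many times, each time along a nonempty set of boundary tori. Then
\[
\liminf_{r\to\infty}\frac{2\pi}r\log TV_r(M)\ge v_3\|M\| .
\]
\end{cor}

\begin{proof}
Expand the Reshetikhin--Turaev vector of a manifold with toroidal boundary in the orthonormal basis of colorings. Its Turaev--Viro invariant is a constant times the sum of the squared moduli of the entries \cite{DKY,BDKY}.

In a double, the entries whose colors agree on the two halves are, up to a phase, sums of squared moduli of the old entries. So the largest modulus of an entry is at least squared at each doubling, while the simplicial volume is doubled. The proof of Theorem \ref{main} provides an entry for $M_\Gamma$ of modulus at least $r^{-C}e^{r\vol(M_\Gamma)/4\pi}$.
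\end{proof}

\section{Future Directions}\label{future}

The main remaining problem for $M_\Gamma$ is the upper bound conjectured in \cite{Be}. Identity \eqref{period} does not address it. The identity shows that some nearby coloring is at least as large as the geometry predicts, but it does not exclude larger contributions.

It would also be desirable to remove the bounded change of colors in Theorem \ref{poly}. Four copies of $P$ form a hyperbolic cone structure on $(N_\Gamma,L_\Gamma)$ with cone angles $2\alpha_e$. By the proof of Proposition \ref{TV}, Theorem \ref{poly} gives the lower bound on the modulus in the conjecture of Wong and Yang \cite{WY} for these cone manifolds, along suitable colorings. Their conjecture asks for all colorings with the right limits.

Finally, Lemma \ref{absorb} uses the freedom to change the color of each edge separately. This freedom is lost for fully augmented links, where several edges belong to one component, and for gluings along tori by arbitrary maps. A way to absorb the insertions in those cases would extend the lower bound to them.

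\end{document}
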